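# Which conjugate gradient methods accelerate? Sharp local rates for nonlinear and Riemannian CG and for LOBPCG

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which classical conjugate gradient (CG) methods keep the square-root rate of linear CG near a nondegenerate minimizer of a nonquadratic function. The Fletcher–Reeves, Dai–Yuan and conjugate descent methods do, as do the three standard hybrids. They satisfy the Chebyshev bound, up to an arbitrarily small loss, at every iteration and without restarts. This holds on any Riemannian manifold, in a neighbourhood whose radius is inverse polynomial in the condition number and independent of the dimension. The Polak–Ribière–Polyak, Hestenes–Stiefel and Liu–Storey methods do not: they can be permanently as slow as steepest descent from an open cone of starting points at the minimizer. We also prove the local accelerated rate conjectured by Knyazev for the LOBPCG eigensolver with block size one, and disprove it for block size two.

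## 1. The problem and previous results

On a convex quadratic with condition number $\kappa$, linear CG satisfies

$$f(x_k)-f_*\le C_k(\kappa)\,(f(x_0)-f_*),\qquad C_k(\kappa)=\Big(\frac{2q^k}{1+q^{2k}}\Big)^2,\quad q=\frac{\sqrt\kappa-1}{\sqrt\kappa+1}.\tag{1}$$

This Chebyshev bound is the exact worst case when the dimension is unrestricted. It gives about $\sqrt\kappa$ iterations per digit, against $\kappa$ for steepest descent, and it is the reason for using CG on nonlinear problems.

Sato [1] defines nine CG methods on Riemannian manifolds and proves $\liminf\|\operatorname{grad}f(x_k)\|=0$ for six of them. Their speed is compared only by experiment. To my knowledge, the best previous results on rates are the following.

* **With restarts.** Restarting every $n$ steps in dimension $n$ gives $n$-step quadratic convergence (Cohen [3]; Smith [4] on manifolds). This says nothing about runs shorter than $n$.
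* **Without restarts.** Convergence can be merely linear (Crowder and Wolfe [5], Powell [6]). The best bounds for smooth strongly convex functions, due to Das Gupta, Freund, Sun and Taylor [8], are no better than those for steepest descent. Karimi and Vavasis [9] obtain acceleration by inserting Nesterov steps.
* **Eigenvalue problems.** Knyazev conjectured in 1986 that CG for the Rayleigh quotient behaves like linear CG as the starting vector approaches the eigenvector [10, §1.5]. He later conjectured a square-root rate for his LOBPCG method [11, (5.5)]. The bounds of Ovtchinnikov [12], Benner and Liang [13], and Shen and Liang [14] give a factor $1-\Theta(1/\kappa)$ per step. Square-root rates have been proved for other eigensolvers, of Nesterov type [15, 16].

Continuity transfers (1) to nonlinear problems for a fixed number of steps only. The question is whether a small early perturbation can destroy acceleration for the rest of the run. The answer depends on the method.

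## 2. Results

All spaces are real and finite-dimensional, and arithmetic is exact.

### 2.1 Nonlinear and Riemannian CG

Let $R$ be a retraction and put $G_k=\operatorname{grad}f(x_k)$. Following [1], the iteration is

$$x_{k+1}=R_{x_k}(t_k\eta_k),\qquad \eta_0=-G_0,\qquad \eta_k=-G_k+\sigma(\omega_k)\frac{\|G_k\|^2}{\Delta_k}\,\mathcal T\eta_{k-1},$$

where $\omega_k=\langle G_k,\mathcal SG_{k-1}\rangle_{x_k}/\|G_k\|^2$. The maps $\mathcal T,\mathcal S$ transport vectors to the next tangent space. They may be nonlinear and may include scaling factors. The denominator $\Delta_k$ is one of

$$\|G_{k-1}\|^2,\qquad \langle G_k,\mathcal T\eta_{k-1}\rangle_{x_k}-\langle G_{k-1},\eta_{k-1}\rangle_{x_{k-1}},\qquad -\langle G_{k-1},\eta_{k-1}\rangle_{x_{k-1}}.$$

The table lists the resulting methods in that order.

| Row | $\sigma(\omega)$ | Methods | Local acceleration |
|---|---|---|---|
| I | $1$ | FR, DY, CD | always |
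| II | $\min\{1,(1-\omega)_+\}$ | hybrids PRP–FR, HS–DY, LS–CD | always |
| III | $1-\omega$ if $\lvert\omega\rvert<0.2$, else $0$ | PRP, HS, LS with Powell's restart test [7] | always |
| IV | $1-\omega$ | PRP, HS, LS | can fail |
| V | $(1-\omega)_+$ | PRP+, HS+, LS+ | can fail |

Take coordinates centred at a minimizer and orthonormal there. Write $|\cdot|$, $\langle\cdot,\cdot\rangle$ and $\nabla$ for the Euclidean objects in these coordinates, and $\Gamma(x)$ for the matrix of the metric. Let the Hessian $A$ at $0$ have spectrum in $[\mu,L]$ with $\mu>0$, and put $\kappa=L/\mu$. Fix $\ell>0$ such that, for $|x|,|s|\le\ell$,

$$|\nabla f(x)-Ax|\le\frac{\mu|x|^2}{\ell},\qquad \|\Gamma(x)-I\|\le\frac{|x|}\ell,\qquad \|DR_x(s)-I\|\le\frac{|s|}\ell,\tag{2}$$

and such that transporting a vector $\xi$ from $x$ to $R_x(s)$ changes its coordinates by at most $(|x|+|s|)|\xi|/\ell$. Such an $\ell$ exists for $f\in C^3$ with any smooth vector transport, its usual scaled version, or an inverse retraction.

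With $\varphi(t)=f(R_{x_k}(t\eta_k))$, we require

$$t_k>0,\qquad |t_k\eta_k|\le\ell/2,\qquad \varphi(t_k)\le\varphi(0),\qquad|\varphi'(t_k)|\le\frac{|x_k|}{\ell}|\varphi'(0)|.\tag{3}$$

This allows exact local line search. After decreasing $\ell$, it also allows a relative tolerance proportional to $\|G_k\|$.

**Theorem 1.** There is an absolute constant $N$ with the following property. Let $0<\delta\le1$ and $|x_0|\le\ell\,(\delta/(2\kappa))^N$. Then every method in rows I–III is well defined, and for all $k$,

$$f(x_k)-f_*\le(1+\delta)\,C_k\big((1+\delta)\kappa\big)\,(f(x_0)-f_*).$$

To my knowledge this is new even for Fletcher–Reeves in $\mathbb R^n$ with exact line search.

**Theorem 2.** For every $0<h\le1/100$ there is a smooth strongly convex $f:\mathbb R^3\to\mathbb R$, with minimum $f(0)=0$ and Hessian condition number $\kappa\in[2/h^2,24/h^2]$ at $0$, with the following property. There are a nonempty open set $Y$ and $\tau_0>0$ such that, from every $x_0=\tau y$ with $y\in Y$ and $0<\tau<\tau_0$, all methods in rows IV and V with exact line search satisfy

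$$f(x_{k+1})\ge(1-700h^2)f(x_k)>0\qquad\text{for all }k\ge3.$$

### 2.2 LOBPCG

Let $K$, $M$ and the preconditioner $T$ be symmetric positive definite. Let $\lambda_1<\lambda_2\le\cdots$ be the eigenvalues of $Kx=\lambda Mx$. Put $\lambda(x)=\langle x,Kx\rangle/\langle x,Mx\rangle$ and $r(x)=Kx-\lambda(x)Mx$.

LOBPCG with block size one minimizes $\lambda$ over $\operatorname{span}\{x_k,Tr(x_k),x_{k-1}\}$ to obtain $x_{k+1}$, with $x_{-1}=0$. Let $\kappa$ be the ratio of the largest to the smallest positive eigenvalue of $T(K-\lambda_1M)$. We will see that

$$\kappa\le\bar\kappa:=\frac{\lambda_{\max}(TK)/\lambda_{\min}(TK)}{1-\lambda_1/\lambda_2}.$$

**Theorem 3.** There is an absolute constant $N$ such that, if $0<\delta\le1$ and $\lambda(x_0)-\lambda_1\le\lambda_1(\delta/(2\bar\kappa))^N$, then for all $k$,

$$\lambda(x_k)-\lambda_1\le(1+\delta)\,C_k\big((1+\delta)\kappa\big)\,(\lambda(x_0)-\lambda_1).$$

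For block size two and $M=T=I$, the plane $X_{k+1}$ is spanned by the two lowest Ritz vectors of $K$ in $X_k+KX_k+X_{k-1}$, with $X_{-1}=\{0\}$.

**Theorem 4.** For every $0<h\le1/100$ there is a symmetric $7\times7$ matrix $K$ with spectrum in $[1,6]$, $\lambda_1=1$, $\lambda_2=2$ and $\lambda_3-\lambda_2\in[h^2/4,h^2/3]$, with the following property. There are planes $X_0$ arbitrarily close to the lowest invariant plane for which the second Ritz value $\vartheta_k$ of $X_k$ satisfies

$$\vartheta_{k+1}-\lambda_2\ge(1-3500h^2)(\vartheta_k-\lambda_2)>0\qquad\text{for all }k\ge2.$$

A square-root dependence on the gap would give an asymptotic factor at most $1-ch$ with $c>0$ fixed. So the conjectured block rate is false.

**Conventions.** We write $a\lesssim b$ if $a\le(2\kappa)^Cb$ for an absolute constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$. A scalar or vector is $O(b)$ if its size is $\lesssim b$. "Small" means at most $(2\kappa)^{-C}$ for a sufficiently large absolute $C$. No constant depends on $k$ or on the dimension.

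## 3. An almost conserved quantity

Let $A$ be symmetric with spectrum in $[\mu,L]$. Consider steps $e_{k+1}=e_k+\alpha_kd_k$ for $0\le k<n\le\infty$, with $e_k\neq0$ for $k<n$. Put

$$g_k=Ae_k,\qquad H_k=\langle e_k,g_k\rangle,\qquad \beta_k=\frac{|g_k|^2}{|g_{k-1}|^2},\qquad \chi_k=\frac{\mu|d_k|^2H_k}{|g_k|^4}.$$

We call this a *run with errors* $\varepsilon_k$ if

$$\big|\langle g_k,d_k\rangle+|g_k|^2\big|\le\varepsilon_k|g_k|^2,\qquad|\langle g_{k+1},d_k\rangle|\le\varepsilon_k|g_k|^2\qquad(k\ge0),\tag{a}$$

$$|d_k+g_k-\beta_kd_{k-1}|\le\varepsilon_k|g_k|\qquad(k\ge1).\tag{b}$$

The run is *standard* if also $|d_0+g_0|\le\varepsilon_0|g_0|$. Dividing $A$ and all $d_k$ by $\mu$ preserves these conditions and $\chi_k$, so we may take $\mu=1$ in Sections 3 and 4.

**Proposition 5.** If $\sum\varepsilon_k\le1/10$, then $\alpha_k>0$ and

$$\frac{\chi_0+3}6\le\chi_k+3\le6(\chi_0+3),\qquad \frac1{2\kappa\chi_k}\le1-\frac{H_{k+1}}{H_k}\le\frac2{\chi_k}.$$

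*Proof.* Since $\mu=1$, we have $|e_k|^2\le H_k\le|g_k|^2\le\kappa H_k$. Put $w_k=-d_k/|g_k|^2$ and $p_k=\alpha_k|g_k|^2$, so that $e_{k+1}=e_k-p_kw_k$. By (a), $\langle w_k,g_k\rangle=1+\theta$ and $\langle w_k,g_{k+1}\rangle=\theta'$ with $|\theta|,|\theta'|\le\varepsilon_k$. Hence

$$p_k\langle w_k,Aw_k\rangle=1+\theta-\theta',\qquad H_k-H_{k+1}=p_k(1+\theta+\theta').\tag{4}$$

As $\chi_k=|w_k|^2H_k$, this gives $\alpha_k>0$ and the second pair of inequalities.

Define
$$\Phi(w,e)=|w|^2\langle e,Ae\rangle-\langle w,e\rangle+2,\qquad\Phi_k=\Phi(w_k,e_k).$$
Since $|\langle w_k,e_k\rangle|\le\sqrt{\chi_k}\le(\chi_k+1)/2$,

$$\tfrac12(\chi_k+3)\le\Phi_k\le\tfrac32(\chi_k+3).\tag{5}$$

For $k+1<n$, let $w'=w_k+g_{k+1}/|g_{k+1}|^2$. Expanding and using (4),

$$\Phi(w',e_{k+1})-\Phi_k=-(\theta+\theta')p_k|w_k|^2+2\theta'H_{k+1}/|g_{k+1}|^2 .$$

Because $p_k|w_k|^2\le1.2$, this has absolute value at most $4.4\varepsilon_k\le3\varepsilon_k\Phi_k$. By (b), $|w_{k+1}-w'|\le\varepsilon_{k+1}/|g_{k+1}|$, so

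$$|\Phi_{k+1}-\Phi(w',e_{k+1})|\le\varepsilon_{k+1}\big(2\sqrt{\chi_{k+1}}+\varepsilon_{k+1}+1\big)\le2\varepsilon_{k+1}\Phi_{k+1}.$$

Thus $\Phi_{k+1}/\Phi_k$ and its reciprocal are both at least $(1-3\varepsilon_k)(1-2\varepsilon_{k+1})$. Multiplying gives $\Phi_0/2\le\Phi_k\le2\Phi_0$. Now apply (5). ∎

For exact linear CG, the equality $\Phi_k=2$ follows from the identities of Hestenes and Stiefel [2]. Proposition 5 shows that large values of $\Phi$ also persist, and that this survives perturbation.

Since $|d_k|^2\le\kappa\chi_k|g_k|^2$, we obtain two consequences when $\sum\varepsilon_k\le1/10$. A standard run has $\chi_0\le1.21$, hence $\chi_k\le25$ and

$$|d_k|\le5\sqrt\kappa\,|g_k|,\qquad H_{k+1}\le\Big(1-\frac1{50\kappa}\Big)H_k.\tag{6}$$

A run with $\chi_0\ge48$ has $\chi_0/12\le\chi_k\le7\chi_0$, and so it stays slow forever:

$$|d_k|\le\sqrt{7\kappa\chi_0}\,|g_k|,\qquad 1-\frac{24}{\chi_0}\le\frac{H_{k+1}}{H_k}\le1-\frac1{14\kappa\chi_0}.\tag{7}$$

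We also need to track the orthogonality of consecutive gradients. Put

$$c_k=\frac{\langle g_{k+1},g_k\rangle}{\alpha_k|g_k|^2}.$$

**Lemma 6.** Suppose steps $j=k-1,k$ satisfy (a) with error $\varepsilon\le1/10$, and $|d_j|\lesssim|g_j|$. Suppose also that $d_k=-g_k+\sigma\beta_kd_{k-1}+O(\varepsilon)|g_k|$ with $|\sigma|\lesssim1$. Then $\alpha_j\asymp1$ and $|g_{j+1}|\le\sqrt\kappa|g_j|$ for these $j$, and

$$c_k=\sigma\Big(c_{k-1}-\frac{(1-\sigma)\beta_k}{\alpha_{k-1}}\Big)+O(\varepsilon).$$

*Proof.* The first assertions follow from (4) and $|d_j|\ge0.9|g_j|$. Using (a), the formula for $d_k$, the relation $\alpha_jAd_j=g_{j+1}-g_j$ and the symmetry of $A$, we get

$$\begin{aligned}
\langle g_{k+1},g_k\rangle&=\sigma\beta_k\langle g_{k+1},d_{k-1}\rangle+O(\varepsilon)|g_k|^2,\\
\langle g_{k+1},d_{k-1}\rangle&=\frac{\alpha_k}{\alpha_{k-1}}\langle d_k,g_k-g_{k-1}\rangle+O(\varepsilon)|g_{k-1}|^2,\\
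\langle d_k,g_k-g_{k-1}\rangle&=\langle g_k,g_{k-1}\rangle-(1-\sigma)|g_k|^2+O(\varepsilon)|g_{k-1}|^2.
\end{aligned}$$

Substitute and divide by $\alpha_k|g_k|^2$. ∎

In a standard run, (a) also gives $c_0=O(\varepsilon_0)$.

## 4. The Chebyshev bound for standard runs

Paige [17] showed that the Ritz values of a perturbed Lanczos process stay near the spectral interval. Greenbaum [18] used his theory to compare perturbed CG with exact CG on another matrix; see also [19]. We follow that strategy. Those bounds deteriorate with the number of steps, so we first prove a version for summable errors that does not.

**Lemma 7.** Let $A$ be symmetric with spectrum in $[\mu,L]$. Let $v_0,\dots,v_n$ be unit vectors with

$$Av_k=a_kv_k-b_kv_{k+1}-b_{k-1}v_{k-1}+\psi_k\qquad(0\le k<n),$$

where $b_{-1}=0$, $0<b_k\le b$ for $0\le k<n-1$, and $b_{n-1}\ge0$. Put $c_k=b_k\langle v_k,v_{k+1}\rangle$, $c_{-1}=0$ and $\nu_k=|\psi_k|+|c_k-c_{k-1}|$. Suppose $0<\delta\le b$ and

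$$\nu:=\sum_{k<n}\nu_k\le2^{-18}\delta^5/b^4.$$

Then the $n\times n$ symmetric tridiagonal matrix $J$ with diagonal $a_k$ and off-diagonal $-b_k$ has spectrum in $[\mu-\delta,L+\delta]$.

*Proof.* Replacing $(A,v_k)$ by $(-A,(-1)^kv_k)$ reduces the upper bound to the lower one. Let $z=\mu-\delta$. Define $\pi_{-1}=0$, $\pi_0=1$ and

$$b_k\pi_{k+1}=(a_k-z)\pi_k-b_{k-1}\pi_{k-1}\qquad(k<n-1).$$

Put $P_{-1}=0$ and $P_k=(a_k-z)\pi_k^2-P_{k-1}$. Then $P_k=b_k\pi_k\pi_{k+1}$ for $k<n-1$. The pivots of $J-zI$ are $P_k/\pi_k^2$, so it suffices to prove that every $P_k$ is positive.

Set

$$W_k=\sum_{j\le k}\pi_jv_j,\quad F_k=\sum_{j\le k}\pi_j\psi_j,\quad S_k=\sum_{j\le k}\pi_j^2,\quad Q_k=\langle W_k,(A-z)W_k\rangle.$$

Let $\tau_0=0$ and, as long as the $\pi_j$ are positive, $\tau_k=\langle W_{k-1},v_k\rangle/\pi_k$. Summing the recurrence gives, for $k<n-1$,

$$(A-z)W_k=b_k(\pi_{k+1}v_k-\pi_kv_{k+1})+F_k.\tag{8}$$

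We use three identities:

$$|W_k|^2=\sum_{j\le k}\pi_j^2(1+2\tau_j),\tag{9}$$

$$Q_k=P_k(1+\tau_k-\tau_{k+1})+\langle W_k,F_k\rangle\qquad(k<n-1),\tag{10}$$

$$Q_k-Q_{k-1}=P_k-P_{k-1}+\pi_k^2\big(c_{k-1}-c_k+\langle v_k,\psi_k\rangle\big)+2\pi_k\langle v_k,F_{k-1}\rangle.\tag{11}$$

Identity (9) is the expansion of the square, and (10) is (8) paired with $W_k$. For (11), write $W_k=W_{k-1}+\pi_kv_k$. Then use (8) at $k-1$ together with
$$\langle v_k,Av_k\rangle=a_k-c_k-c_{k-1}+\langle v_k,\psi_k\rangle.$$

Let $\theta=\delta/(4b)$ and $r=(1+\theta^2)^{-1/2}$, so that $1-r\ge\theta^2/4$. Put $E_k=(1-r)^{-1}\sum_{i\le k}r^{k-i}\nu_i$. Then

$$\sum_kE_k\le\nu/(1-r)^2\le\delta/48 .$$

We prove by induction that

$$P_k\ge\delta S_k/4,\qquad\text{and, if }k<n-1,\quad|\tau_{k+1}-\tau_k|\le12E_k/\delta.$$

Assume this for indices below $k$. Then $\pi_0,\dots,\pi_k>0$, and $|\tau_j|\le1/4$ for $j\le k$. By (9), $Q_k\ge\delta|W_k|^2\ge\delta S_k/2$.

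For $j<k$ we have $\pi_{j+1}=P_j/(b_j\pi_j)\ge\theta\sqrt{S_j}$, so $S_{j+1}\ge r^{-2}S_j$. Hence $\pi_i\le r^{k-i}\sqrt{S_k}$ for $i\le k$, and

$$Z_k:=\Big(\sum_{j\le k}\pi_j\Big)\Big(\sum_{i\le k}\pi_i\nu_i\Big)\le S_kE_k.$$

Summing (11) gives $|Q_k-P_k|\le2Z_k$. Therefore $P_k\ge\delta S_k/2-\delta S_k/24\ge\delta S_k/4$. If $k<n-1$, it follows that $\pi_{k+1}>0$. Since $|\langle W_k,F_k\rangle|\le Z_k$, identity (10) gives
$$|\tau_{k+1}-\tau_k|\le3Z_k/P_k\le12E_k/\delta.\qquad∎$$

**Proposition 8.** There is an absolute constant $N_0$ with the following property. Let $0<\delta\le1$. Consider a standard run with $\sum\varepsilon_k\le(\delta/(2\kappa))^{N_0}$ that is infinite or ends with $e_n=0$. Then $H_k\le(1+\delta)C_k((1+\delta)\kappa)H_0$ for all $k$.

*Proof.* By (6) and Lemma 6 with $\sigma=1$, we have $\alpha_k\asymp1$, $\beta_k\lesssim1$ and $\sum|c_k-c_{k-1}|\lesssim\sum\varepsilon_k$. Applying $A$ to (b) gives

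$$Ag_k=\frac{g_k-g_{k+1}}{\alpha_k}+\frac{\beta_k}{\alpha_{k-1}}(g_k-g_{k-1})+O(\varepsilon_k)|g_k|,\tag{12}$$

where terms containing $\beta_0$ are omitted. This is the recurrence of Lemma 7 with

$$v_k=\frac{g_k}{|g_k|},\qquad a_k=\frac1{\alpha_k}+\frac{\beta_k}{\alpha_{k-1}},\qquad b_k=\frac{|g_{k+1}|}{\alpha_k|g_k|}\lesssim1.$$

The two definitions of $c_k$ agree. If $g_n=0$, take any unit vector as $v_n$.

Choose $N_0$ large. For every finite $m\le n$, Lemma 7 then places the spectrum of the $m\times m$ matrix $J$ in $[1-\delta/4,\kappa+\delta/4]$. Its condition number is at most $(1+\delta)\kappa$.

Let $\hat g_k\in\mathbb R^m$ be $|g_k|$ times the $k$th coordinate vector for $0\le k<m$, and let $\hat g_m=0$. Put $\hat d_0=-\hat g_0$ and $\hat d_k=-\hat g_k+\beta_k\hat d_{k-1}$. Relation (12) holds for $J$ and $\hat g_k$ with no error term. By induction, $\hat g_{k+1}=\hat g_k+\alpha_kJ\hat d_k$. Also $\hat g_{k+1}\perp\hat d_k$.

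This is therefore exact linear CG for $J$, terminating at step $m$. By (4), its squared energy error after $k$ steps is $\sum_{j=k}^{m-1}p_j$. The classical bound (1) gives

$$\sum_{j=k}^{m-1}p_j\le C_k((1+\delta)\kappa)\sum_{j=0}^{m-1}p_j.$$

Take $m=n$, or let $m\to\infty$. By (4), $H_j-H_{j+1}$ lies between $(1-2\varepsilon_j)p_j$ and $(1+2\varepsilon_j)p_j$. Since $H_n=0$ or $H_j\to0$, the claim follows. ∎

## 5. Proof of Theorem 1

Rescale so that $\mu=\ell=1$ and $f_*=0$. Put

$$e_k=x_k,\qquad\alpha_k=t_k,\qquad d_k=\frac{x_{k+1}-x_k}{t_k},\qquad\rho_k=\sqrt{H_0}\Big(1-\frac1{50\kappa}\Big)^{k/2}.$$

Then $\rho_{k-1}\le2\rho_k$ and $\sum\sqrt{\rho_k}\lesssim\sqrt{|x_0|}$.

**One step.** By (2), for $|x|,|s|\le1$,

$$\big|f(x)-\tfrac12\langle x,Ax\rangle\big|\le|x|^3/3,\qquad|R_x(s)-x-s|\le|s|^2/2.\tag{13}$$

Suppose $|x_j|\le\rho_j$ and $\eta_j$ is a descent direction. By (13), $\varphi(t)>\varphi(0)$ when $|t\eta_j|=1/2$. So $\varphi$ has an interior minimizer on the allowed interval, and a step satisfying (3) exists.

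For any such step, (13) gives first $|x_{j+1}|\lesssim|x_j|$ and then $|t_j\eta_j|\lesssim|x_j|$. Consequently:

* $G_j$, $\nabla f(x_j)$ and $\mathcal SG_j$ all equal $g_j+O(\rho_j)|g_j|$;
* $d_j$, $\mathcal T\eta_j$ and $DR_{x_j}(t_j\eta_j)\eta_j$ all equal $\eta_j+O(\rho_j)|\eta_j|$.

The last condition in (3) now yields

$$|\langle g_{j+1},d_j\rangle|+|\langle G_{j+1},\mathcal T\eta_j\rangle_{x_{j+1}}|\lesssim\rho_j|g_j||\eta_j|.\tag{14}$$

**Induction.** Write $\sigma_k=\sigma(\omega_k)$. In rows I–III we have $0\le\sigma_k\le1.2$. We show the following for every $k$ with $x_k\ne0$.

1. $|\eta_k|\lesssim|g_k|$, $\langle G_k,\eta_k\rangle_{x_k}=-(1+O(\rho_k))|g_k|^2$, and (a) holds with error $O(\rho_k)$.
2. $d_k=-g_k+\sigma_k\beta_kd_{k-1}+O(\rho_k)|g_k|$.
3. Condition (b) holds with error $O(\sqrt{\rho_k})$.

For $k=0$, with the $d_{-1}$ terms omitted, these follow from $\eta_0=-G_0$. Assume them below $k$. The earlier steps then form a standard run with total error at most $1/10$. By (6),

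$$|x_k|\le\rho_k,\qquad|g_k|\le\sqrt\kappa|g_{k-1}|,\qquad|\eta_{k-1}|\le6\sqrt\kappa|g_{k-1}|.\tag{15}$$

By (14) and claim 1 at $k-1$, each choice of denominator satisfies $\Delta_k=(1+O(\rho_k))|g_{k-1}|^2$. In particular, the coefficient of $\mathcal T\eta_{k-1}$ in $\eta_k$ lies in $[0,3\beta_k]$. This crude bound, with (14) and (15), gives the first two parts of claim 1. So $\eta_k$ is a descent direction, and (14) at $j=k$ gives (a). The precise estimate of $\Delta_k$ gives claim 2.

For row I, claim 3 follows from claim 2. For rows II and III, the definition of $\omega_j$ gives

$$\omega_j\beta_j=\alpha_{j-1}c_{j-1}+O(\rho_j).\tag{16}$$

By Lemma 6, for $1\le j\le k$,

$$c_j=\sigma_j(\omega_j-1+\sigma_j)\beta_j/\alpha_{j-1}+O(\rho_j),$$

and $c_0=O(\rho_0)$.

* In row II, $\sigma(\omega-1+\sigma)\le0$ and $0\le1-\sigma\le\omega_+$. So $(c_{k-1})_+\lesssim\rho_k$.
* In row III, $\sigma(\omega-1+\sigma)=0$ and $|1-\sigma|\le5|\omega|$. So $|c_{k-1}|\lesssim\rho_k$.

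In both cases (16) gives $|1-\sigma_k|\beta_k\lesssim\rho_k$. Since $|1-\sigma_k|\le1$,

$$|(1-\sigma_k)\beta_kd_{k-1}|\lesssim|1-\sigma_k|\sqrt{\beta_k}\,|g_k|\lesssim\sqrt{\rho_k}\,|g_k|.$$

This proves claim 3.

The constants do not grow with $k$. Those in claim 1 come only from (14), (15) and the bound $3\beta_k$. Those in claim 2 depend only on claim 1, and those in claim 3 only on claims 1 and 2.

The whole iteration is thus a standard run with total error $\lesssim\sqrt{|x_0|}$. Apply Proposition 8 with $\delta/3$, and use $f(x_k)=\frac12H_k(1+O(|x_0|))$. ∎

## 6. Proof of Theorem 3

In this section the implicit constants are powers of $2\bar\kappa$. A congruence by $T^{1/2}$ makes $T=I$. By scaling, assume that $\lambda_1=1$ and that $A=K-M$ has smallest positive eigenvalue $1$. Let $u$ be a unit vector in $\ker A$. We consider runs for $A$ on $u^\perp$.

We have $A\preceq K$, and $A\succeq(1-1/\lambda_2)K$ as quadratic forms on the $M$-orthogonal complement of $u$. By the Courant–Fischer theorem,

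$$(1-1/\lambda_2)\lambda_{\min}(K)\le1\le\kappa\le\lambda_{\max}(K).$$

Hence $\kappa\le\bar\kappa$, $\|M\|\le\|K\|\le\bar\kappa$ and $\langle u,Mu\rangle=\langle u,Ku\rangle\ge1/\bar\kappa$.

**Lemma 9.** Let $\lambda(x_0)-1$ be small. Let $x_1$ minimize $\lambda$ over any subspace containing $x_0$ and $r(x_0)$, and continue by LOBPCG with block size one. Scale the iterates as $x_k=u+e_k$ with $e_k\perp u$, and put

$$s_k=e_{k+1}-e_k,\qquad\alpha_k=-\langle g_k,s_k\rangle/|g_k|^2,\qquad d_k=s_k/\alpha_k.$$

This is a run with total error $\lesssim|e_0|$. It is standard if the first subspace is $\operatorname{span}\{x_0,r(x_0)\}$.

*Proof.* We have $\lambda(x)-1\ge\sin^2\angle(x,u)/\bar\kappa$, and $\lambda(x_k)$ is nonincreasing. So the scaling is possible and every $e_k$ is small. For small $e\perp u$,

$$\lambda(u+e)-1=\frac{\langle e,Ae\rangle}{\langle u,Mu\rangle}(1+O(|e|)),\qquad r(u+e)=Ae+O(|e|^2).\tag{17}$$

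The vector $\tilde g_k=r(x_k)-\langle r(x_k),u\rangle x_k$ lies in the trial space and in $u^\perp$, and it equals $g_k+O(|e_k|^2)$. Comparing $x_{k+1}$ with $x_k-\tilde g_k/\kappa$ gives

$$H_{k+1}\le\big(1-1/\kappa+O(|e_k|)\big)H_k\le\big(1-1/(2\kappa)\big)H_k.$$

Therefore $|s_k|\asymp|g_k|$ and $|e_k|\le\rho_k:=\sqrt{H_0}\,(1-1/(2\kappa))^{k/2}$.

The residual $r(x_{k+1})$ is orthogonal to the trial space. That space contains $s_k$ and $\tilde g_k$, and also $s_{k-1}$ if $k\ge1$. Thus

$$|\langle g_{k+1},s_k\rangle|+|\langle g_{k+1},g_k\rangle|\lesssim\rho_k|g_{k+1}||g_k|,\qquad|\langle g_{k+1},s_{k-1}\rangle|\lesssim\rho_k|g_{k+1}||g_{k-1}|.\tag{18}$$

Now $H_k-H_{k+1}=-\langle g_k+g_{k+1},s_k\rangle=(\alpha_k+O(\rho_k))|g_k|^2$. It follows that $\alpha_k\asymp1$ and $|d_k|\asymp|g_k|$, and that (a) holds with error $O(\rho_k)$.

For $k\ge1$, write $d_k=-a\tilde g_k+bd_{k-1}$. By (18) the two summands are nearly orthogonal, so $|a|\lesssim1$ and $|b|\lesssim|g_k|/|g_{k-1}|$. Pairing with $g_k$ gives $a=1+O(\rho_k)$. Pairing with $g_k-g_{k-1}$ gives

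$$\langle d_k,g_k-g_{k-1}\rangle=-|g_k|^2+b|g_{k-1}|^2+O(\rho_k)|g_k||g_{k-1}|.$$

By the symmetry of $A$ and (18), the left side equals

$$\alpha_k^{-1}\langle g_{k+1}-g_k,s_{k-1}\rangle=O(\rho_k)|g_k||g_{k-1}|.$$

So $b=\beta_k+O(\rho_k)|g_k|/|g_{k-1}|$, which is (b) with error $O(\rho_k)$.

If the first subspace is $\operatorname{span}\{x_0,r(x_0)\}$, then $d_0=-a\tilde g_0$ with $a=1+O(\rho_0)$, so the run is standard. Finally, $\sum\rho_k\lesssim|e_0|$. ∎

Theorem 3 follows from Lemma 9, Proposition 8 with $\delta/3$, and (17). ∎

## 7. Proof of Theorem 2

On a quadratic in $\mathbb R^3$, CG would stop after three steps. A cubic term leaves a tiny gradient instead. At that point FR effectively restarts, because its coefficient is quadratic in the new gradient. The PRP coefficient is linear in it, and this can put the iteration in the slow regime (7).

From now on $h$ is fixed, and implicit constants may depend on $h$. With exact line search in Euclidean space the three denominators $\Delta_k$ agree. So it suffices to treat PRP and show that its coefficients are positive.

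**The function.** In an orthonormal basis $v_0,v_1,v_2$, let

$$A=\begin{pmatrix}h^2&-h^2&0\\-h^2&2h^2&-h\\0&-h&2\end{pmatrix}.$$

Here $\operatorname{tr}A^{-1}=5/h^2+1$. The extreme eigenvalues satisfy $h^2/6\le\mu\le h^2$ and $2\le L\le4$.

Linear CG from $y_0=A^{-1}v_0$ visits $y_0,y_1,y_2,0$. Its gradients are $v_0,\ v_1,\ v_2/h$, and its directions are

$$-v_0,\qquad-(v_0+v_1),\qquad-y_2,\qquad\text{where } y_2=v_2/h+(v_0+v_1)/h^2.$$

Put $\xi(x)=h\langle v_2,Ax\rangle$ and $w=(v_1-v_0)/(2h^2)-v_2$. Define the cubic form

$$\Psi(x)=\xi(x)^2\langle w,x\rangle-\tfrac23\langle w,y_2\rangle\xi(x)^3.$$

Since $\xi(y_0)=\xi(y_1)=0$ and $\xi(y_2)=1$, we have $\nabla\Psi(y_0)=\nabla\Psi(y_1)=0$ and $\nabla\Psi(y_2)=w$.

Let $f=\frac12\langle x,Ax\rangle+\Psi(x)$ near $0$. Cut off $\Psi$ smoothly at a sufficiently small radius, so that $A/2\preceq\nabla^2f\preceq2A$ everywhere.

**The first three steps.** Starting at $\tau y$ is equivalent to starting at $y$ for the rescaled function $\frac12\langle x,Ax\rangle+\tau\Psi(x)$. Take $y=y_0$ first. The next two iterates are still exactly $y_1$ and $y_2$, because $w\perp v_0+v_1$. The gradient at $y_2$ is $G_2=v_2/h+\tau w$. The PRP coefficient is

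$$\langle G_2,G_2-v_1\rangle=\frac1{h^2}-\tau\Big(\frac2h+\frac1{2h^2}\Big)+O(\tau^2).$$

Therefore

$$d_2=-y_2+\tau(z+hy_2)+O(\tau^2),\qquad z:=v_0/h^2+(v_0+v_1)/h.$$

Since $\langle z,Ay_2\rangle=0$, the line search gives the iterate $\tau z+O(\tau^2)$. Its gradient is $\tau\gamma+O(\tau^2)$, where

$$\gamma=Az=v_0-(1-h)v_1-v_2.$$

The next PRP coefficient is $\tau h+O(\tau^2)$. So $d_3=\tau d+O(\tau^2)$, with $d=-\gamma-hy_2$.

We have $|\gamma|^2\le3$ and $\langle z,\gamma\rangle=h^{-2}+1$. Since $\gamma\perp y_2$, we also have $|d|^2>2/h^2$. Hence

$$\lim_{\tau\to0}\chi_3=\frac{\mu|d|^2\langle z,\gamma\rangle}{|\gamma|^4}>\frac1{27h^2}>48 .$$

Moreover $\langle d,Ay_2\rangle=\langle d,v_2\rangle/h=0$. So the next limiting gradient $\gamma+\alpha Ad$ is orthogonal to both $d$ and $y_2$, and hence to $\gamma$. Thus $c_3\to0$.

Now let $y$ vary. By the implicit function theorem, the first three steps depend smoothly on $(\tau,y)$ near $(0,y_0)$. At $\tau=0$ the third iterate vanishes for every $y$. So that iterate, its gradient, the third coefficient and $d_3$ are each $\tau$ times a smooth function of $(\tau,y)$. Consequently $\chi_3$ and $c_3$ extend continuously to $(0,y_0)$.

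Choose a small neighbourhood $Y$ of $y_0$ and a small $\tau_0$. Then $\chi_3$ is bounded and exceeds $1/(27h^2)$, the first three coefficients are positive, and $|x_3|+|c_3|$ is as small as we wish.

**All later steps.** Return to the original scale, with $e_k=x_k$. Let

$$\rho_k=\sqrt{H_3/\mu}\,\Big(1-\frac1{14\kappa\chi_3}\Big)^{(k-3)/2}.$$

We claim that the steps from index $3$ onward form a run with total error $O(|x_3|+|c_3|)$.

Exact line search gives $\langle G_k,d_k\rangle=-|G_k|^2$ and $G_{k+1}\perp d_k$. Also $G_k=g_k+O(|x_k|^2)$. So (a) holds with error $O(|x_k|)$ whenever $|d_k|\lesssim|g_k|$, and in particular for $k=3$.

Suppose steps $3,\dots,k-1$ form a run with total error at most $1/10$. By (7), $|x_k|\le\rho_k$ and $|d_{k-1}|\asymp|g_{k-1}|\asymp|g_k|$, with constants independent of $k$. The PRP coefficient is

$$\sigma_k\beta_k=\beta_k-\alpha_{k-1}c_{k-1}+O(\rho_k),$$

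where we now use $\sigma_k$ for its ratio to $\beta_k$. Thus $|\sigma_k|\lesssim1$ and $|d_k|\lesssim|g_k|$. Condition (a) holds with error $O(\rho_k)$, and (b) holds with error $O(\rho_k+|c_{k-1}|)$. Lemma 6 gives $c_k=O(\rho_k)$ for $k\ge4$. The total error is therefore $O(|x_3|+|c_3|)\le1/10$, which closes the induction.

The coefficients stay positive, because $\beta_k\ge1/(2\kappa)$ by (7) and the correction is small. By (7) again, $H_{k+1}\ge(1-648h^2)H_k$ for all $k\ge3$. Since $f(x_k)=\frac12H_k(1+O(|x_3|))$, the theorem follows. ∎

**Remark (locality is necessary in Theorem 1).** Alter the quadratic $\frac12\langle x,Ax\rangle$ in a tiny ball around $x_0=z+y_2$, changing its values only slightly, so that its gradient at $x_0$ becomes $|\gamma|^2y_2/(h|y_2|^2)$. Then FR with exact line search moves to $z$ and chooses the direction $d$. From there it is a run with zero errors, and by (7) it is slow forever.

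## 8. Proof of Theorem 4

**The matrix.** Use an orthonormal basis $u_1,u_2,v_0,\dots,v_4$. Let $K=\operatorname{diag}(1,2)\oplus(B+2I)$, where

$$B=\begin{pmatrix}2h^2&h\\h&1\end{pmatrix}\oplus\begin{pmatrix}1&-1&0\\-1&2&-1\\0&-1&1+h^2\end{pmatrix}$$

acts on $V=\operatorname{span}\{v_0,\dots,v_4\}$. The two blocks are positive definite, and their inverses have traces $h^{-2}+2$ and $3h^{-2}+3$. Also $B(v_2+v_3+v_4)=h^2v_4$. Hence

$$h^2/4\le\mu:=\lambda_{\min}(B)\le h^2/3,\qquad\|B\|\le4,\qquad\langle v_4,B^{-1}v_4\rangle=h^{-2}.$$

**The iteration near the solution.** Put $B_1=B+I$ and $B_2=B$. Write $X_k=\operatorname{span}\{u_1+E_1^k,\ u_2+E_2^k\}$ with $E_j^k\in V$. Since $K(u_j+E)=j(u_j+E)+B_jE$, the trial space is exactly $X_k\oplus Z_k$, where

$$Z_k=\operatorname{span}\{B_jE_j^k,\ E_j^k-E_j^{k-1}:j=1,2\}.$$

The differences are omitted for $k=0$. The Rayleigh–Ritz step minimizes the sum of the two Ritz values over planes in the trial space. For a plane with coordinates $E=(E_1,E_2)$, this sum is

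$$3+\langle E_1,B_1E_1\rangle+\langle E_2,B_2E_2\rangle+O(|E|^4).\tag{19}$$

Start from

$$E_1^0=\tau B_1^{-1}v_1,\qquad E_2^0=\tau B^{-1}(v_1+v_2),$$

and let $\tau\to0$. The sum of the Ritz values is nonincreasing and $\lambda_3>\lambda_2$. So every $X_k$ has the above form, with $E^k=O(\tau)$.

Suppose that $E^k/\tau$ converges, and that the nonzero listed generators of $Z_k$, divided by $\tau$, converge to independent vectors. By (19), $E_j^{k+1}/\tau$ then converges to the unique minimizer of $\langle E,B_jE\rangle$ over $\lim(E_j^k/\tau)+\lim Z_k$. We apply this three times. Below, "residual" means $\lim B_jE_j^k/\tau$, and "step" means $\lim(E_j^{k+1}-E_j^k)/\tau$.

*Step $k=0$.* Here $Z_0=\operatorname{span}\{v_1,v_2\}$. The two steps are $-v_1/2$ and $-(v_1+v_2)$. The new residuals are $-hv_0/2$ and $v_3-hv_0$.

*Step $k=1$.* These four vectors are independent, and $Z_1\subseteq Z_0+BZ_0=\operatorname{span}\{v_0,\dots,v_3\}$. So $Z_1$ equals this space for small $\tau$.

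Now $E_1^1\in E_1^0+Z_0\subseteq Z_1$, so the trial space contains $u_1$. It follows that $E_1^k=0$ exactly for all $k\ge2$.

The step of the first column is a nonzero multiple of $p$, and the step of the second is $s$, where

$$p=2v_0-hv_1,\qquad s=v_0/h-v_1-v_2-v_3.$$

Indeed, $B_1p$ is parallel to $v_0$. Also $Bs=hv_0-v_3+v_4$, so the new second residual is $v_4$, which is orthogonal to $Z_1$.

*Step $k=2$.* Now $Z_2\to\operatorname{span}\{v_4,p,s\}$. Since $v_4\perp p,s$, the step of the second column is a nonzero vector in this space that is $B$-orthogonal to $p$ and $s$. It is therefore parallel to

$$d=-v_4+\frac56s-\frac1{3h}p=\frac{v_0}{6h}-\frac{v_1}2-\frac56(v_2+v_3)-v_4.$$

To check this, note that $Bd=-\frac h6v_0-\frac13v_1+\frac16v_3-(\frac16+h^2)v_4$ is orthogonal to $p$ and $s$.

**All later steps.** For $k\ge2$ we have $X_k=\operatorname{span}\{u_1,x_k\}$ with $x_k=u_2+E_2^k$, and $\vartheta_k=\lambda(x_k)$. The vector $x_3$ minimizes $\lambda$ over a subspace of $u_1^\perp$ containing $x_2$ and $r(x_2)$. For $k\ge3$, the vector $x_{k+1}$ minimizes $\lambda$ over $\operatorname{span}\{x_k,Kx_k,x_{k-1}\}$.

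Apply Lemma 9 to $K$ restricted to $u_1^\perp$. It shows that $(E_2^k)_{k\ge2}$ is a run for $B$ with total error $O(\tau)$. Since $\langle v_4,d\rangle=-1$, its initial value of $\chi$ tends to

$$\mu\,|d|^2\,\langle v_4,B^{-1}v_4\rangle>\frac{h^2}4\cdot\frac1{36h^2}\cdot\frac1{h^2}=\frac1{144h^2}>48.$$

For small $\tau$, (7) gives $H_{k+1}\ge(1-3456h^2)H_k$ for all $k\ge2$. Finally $\vartheta_k-2=H_k/(1+|E_2^k|^2)$ and $E_2^k=O(\tau)$ uniformly in $k$. The theorem follows. ∎

## 9. Scope

The exponent $N$ is not optimized, and the radius obtained is far smaller than one would use in practice. Theorem 1 needs a line search tolerance that shrinks with the gradient, so it does not cover fixed Wolfe constants. Theorem 3 assumes that $\lambda_1$ is simple. The starting planes in Theorem 4 are special, since one Ritz vector becomes exact after two steps. They rule out a general square-root bound for block LOBPCG, but leave open its behaviour from random starting blocks.
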